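\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ls}{\lesssim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\dr}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ph}{\varphi}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ba}{\mathbf{a}}
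\newcommand{\bn}{\mathbf{n}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\av}[1]{\langle #1 \rangle}
\DeclareMathOperator{\dv}{div}

\title[Sharpness for the $\Phi^4$ model in the continuum]{Sharpness of the phase transition of the $\Phi^4$ model in the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The dynamic $\Phi^4$ model in the plane is shown to have two ergodic invariant measures of opposite, non-zero magnetisation as soon as the mass is below the value at which the susceptibility diverges. The $\Phi^4_2$ and $\Phi^4_3$ field theories are shown to be spontaneously magnetised throughout this range. The magnetisation is at least an explicit multiple of the square root of the distance to the critical point.
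\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the loss of ergodicity of the stochastic quantisation equation
\begin{equation}
\label{e:X}
\dr_t X = \Delta X - (1+\mu) X - \la X^{:3:} + h + \sqrt2\, \xi \qquad \text{on } \R_+ \times \R^2 .
\end{equation}
The noise $\xi$ is white in space and time, and $X^{:3:}$ is the Wick cube. The coupling constant $\la>0$ is fixed, the mass parameter $\mu \in \R$ acts as a temperature, and $h \ge 0$ is an external field. We identify the value of $\mu$ below which the equation with $h=0$ has more than one invariant measure.

Equation \eqref{e:X} is the Langevin dynamics, for $d=2$, of the $\Phi^4_d$ field theory. This is the measure with formal density
\begin{equation}
\label{e:formal}
\exp\Big( - \int_{\R^d} \Big[ \frac{\la}{4} \ph^{:4:} + \frac{\mu}{2} \ph^{:2:} - h \ph \Big] \Big)
\end{equation}
with respect to the free field of unit mass, with a further mass renormalisation when $d=3$. It has two natural critical points. One is the value $\mu_c$ at which the susceptibility becomes infinite as $\mu$ decreases. The other is the value below which the symmetry $\ph \mapsto -\ph$ is spontaneously broken. The transition is called \emph{sharp} if the two coincide.

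Symmetry breaking for very negative $\mu$ was proved by Glimm, Jaffe and Spencer \cite{GJS} for $d=2$, and by Fr\"ohlich, Simon and Spencer \cite{FSS} for $d=3$. Finer results in that regime were obtained in \cite{CGW}. The approach to the critical point from above was studied by Glimm and Jaffe \cite{GJ74} and by McBryan and Rosen \cite{MR}. These works leave room for an intermediate phase, that is, an interval of masses with infinite susceptibility and no magnetisation.

On a lattice there is no such phase. This was proved by Aizenman, Barsky and Fern\'andez \cite{ABF} for the Ising and $\ph^4$ models, and a short proof for the Ising model was later found by Duminil-Copin and Tassion \cite{DCT}. See \cite{GPPS} for further results on the lattice $\ph^4$ model. The lattice theorem does not answer the question in the continuum, because it takes the volume to infinity at a fixed mesh, and the two limits need not commute near a critical point.

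\smallskip

On the dynamical side, Da Prato and Debussche \cite{dPD} solved \eqref{e:X} on the torus, and Mourrat and Weber \cite{MW} solved it in the plane. Bauerschmidt, Dagallier and Weber \cite{BDW} proved that for $h=0$ the invariant measure is unique whenever $\mu>\mu_c$. In three dimensions, uniqueness was obtained at high temperature in \cite{DHYZ}, and up to the critical temperature by Peroni and Weber \cite{PW}. The other half of the picture is left open in \cite[Section~1]{BDW}, where two ergodic invariant measures of opposite magnetisation are predicted for every $\mu<\mu_c$. We prove this prediction.

\smallskip

The argument has two parts. The first takes place on a torus. Let $M$ be the magnetisation in the field $h$ and $\chi$ the susceptibility at zero field. We show that every lattice approximation of \eqref{e:formal} satisfies
\begin{equation}
\label{e:key}
-3 \la\, M \, \dr_\mu M \ \ge\ 1 - \frac{\dr_h M}{\chi} .
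\end{equation}
Neither the mesh nor the counterterms appear in this inequality, so its consequences survive the continuum limit. It is a relative of the inequalities of \cite{AG,ABF}. We prove it by averaging the Simon--Lieb inequality over the random set used in \cite{DCT}, and then passing to the Simon--Griffiths limit \cite{SG}. In this limit the couplings between different lattice sites, which are the ones that diverge in the continuum, drop out.

Inequality \eqref{e:key} only gives information about large tori in a positive field. The second part converts this into a statement about \eqref{e:X} in the plane with $h=0$, by the method of Mourrat and Weber. They subtract the Gaussian part of the solution and test the remaining equation against a high power of the unknown, which gives bounds that do not depend on the volume. These bounds grow slowly at infinity, and the growth is then absorbed by a Gronwall argument that runs through a whole scale of exponential weights. In \cite{MW} this gives well-posedness. Here it gives a comparison principle, and from it a maximal solution defined for all $t \in \R$. This solution is an upper semicontinuous function of the noise and of the field. A lower bound on the magnetisation on tori is therefore inherited by a single, Euclidean invariant, stationary solution in the plane.

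Local a priori bounds that ignore initial and boundary data were proved by Moinat and Weber \cite{MoW}, and a version for \eqref{e:X} is in \cite{BDW}. We derive the form that we need. Extremal solutions were used on the torus by Gess and Tsatsoulis \cite{GT}, and the stationary coupling of the field with its Gaussian part is taken from Gubinelli and Hofmanov\'a \cite{GH}.

\subsection{Statement of the main results}
\label{s:results}

Let $d \in \{2,3\}$, $L \ge 1$ and $\eps = 2^{-n} L$. On the discrete torus $(\eps \Z / L \Z)^d$, consider the probability measure with density proportional to
\begin{equation}
\label{e:lattice}
\exp \Big( - \eps^d \sum_x \Big[ \frac12 |\na_\eps \ph_x|^2 + \frac{1+\mu - C_\eps}{2}\, \ph_x^2 + \frac{\la}{4} \ph_x^4 - h \ph_x \Big] \Big).
\end{equation}
With $G_\eps$ the Green function of $1-\Delta_\eps$ on $\eps\Z^d$, the counterterm is
$$
C_\eps = 3 \la G_\eps(0) \quad (d=2), \qquad C_\eps = 3\la G_\eps(0) - 6 \la^2 \eps^3 \sum_x G_\eps(x)^3 \quad (d=3).
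$$
Other conventions only shift $\mu$ by a constant. For $h=0$, the measures \eqref{e:lattice} converge weakly, as $\eps \to 0$, to the $\Phi^4_d$ measure $\nu_{L,\mu}$ on the torus of side $L$. See \cite{GRS} for $d=2$ and \cite{Park,HM,GH} for $d=3$. Our estimates are uniform in $\eps$, and would apply equally to limits along a subsequence.

Let $\Phi$ be the integral of $\ph$ over the torus, and let $\nu_{L,\mu,h}$ be the probability measure proportional to $e^{h\Phi}\nu_{L,\mu}$. The \emph{susceptibility} and the \emph{magnetisation} are
$$
\chi_L(\mu) = L^{-d} \int \Phi^2 \, \d \nu_{L,\mu}, \qquad M_L(\mu,h) = L^{-d} \int \Phi \, \d \nu_{L,\mu,h}.
$$
The \emph{critical point} and the \emph{spontaneous magnetisation} are
$$
\mu_c = \inf \Big\{ \mu : \limsup_{L \to \infty} \chi_L(\mu) < \infty \Big\}, \qquad m^*(\mu) = \lim_{h \downarrow 0}\, \limsup_{L \to \infty} M_L(\mu,h).
$$
The limit exists because $M_L$ is increasing in $h$. It is known that $\mu_c$ is finite, see \cite{BFS,GJS,FSS} and \cite[Section~1]{BDW}.

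As in \cite{BDW}, we regard \eqref{e:X} with $h=0$ as a Markov process on the H\"older--Besov space $\cC^{-\alpha}$ with weight $\av{x}^{-\si}$, for some small $\alpha,\si>0$. The definition is recalled in Section~\ref{s:phases}. For two measures on this space, we write $\nu \preceq \nu'$ if they can be coupled so that $\ph'-\ph$ is a non-negative distribution.

\begin{thm}[Two phases in the plane]
\label{t:dyn}
Let $d=2$, $h=0$, $\la>0$ and $\mu \in \R$. Equation \eqref{e:X} has an invariant measure $\nu^+$ with the following properties, where $\nu^-$ is the image of $\nu^+$ under $\ph \mapsto -\ph$.
\begin{enumerate}
\item The measures $\nu^\pm$ are ergodic for the dynamics, invariant under all isometries of the plane, and mixing under translations.
\item Every invariant measure $\nu$ satisfies $\nu^- \preceq \nu \preceq \nu^+$.
\item The mean of $\nu^+$ is a constant $m^+(\mu) \ge m^*(\mu)$. For every $\mu<\mu_c$,
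$$
m^+(\mu) \ge \Big( \frac{2(\mu_c-\mu)}{3\la} \Big)^{1/2},
$$
and in particular $\nu^+ \neq \nu^-$.
\end{enumerate}
\end{thm}

The lower bound comes from the next result, which also holds in three dimensions.

\begin{thm}[Sharpness for the $\Phi^4_2$ and $\Phi^4_3$ theories]
\label{t:static}
Let $d \in \{2,3\}$ and $\la>0$. If $\mu>\mu_c$, then $m^*(\mu)=0$. If $\mu<\mu_c$, then
\begin{equation}
\label{e:beta}
m^*(\mu) \ge \Big( \frac{2(\mu_c-\mu)}{3\la} \Big)^{1/2}.
\end{equation}
Moreover, for every $h>0$,
\begin{equation}
\label{e:delta}
\limsup_{L \to \infty} M_L(\mu_c,h) \ge (h/\la)^{1/3}.
\end{equation}
\end{thm}

\begin{rem}
Together with \cite[Theorem~1.1]{BDW}, Theorem~\ref{t:dyn} shows that the equation in the plane with $h=0$ has one invariant measure for $\mu>\mu_c$, and more than one for $\mu<\mu_c$.
\end{rem}

\begin{rem}
In terms of critical exponents, \eqref{e:beta} and \eqref{e:delta} are the mean-field bounds $\beta \le 1/2$ and $\delta \ge 3$. For the mean-field equation of state $h = M/\chi + \la M^3$, with $1/\chi = \mu - \mu_c$, the inequality \eqref{e:key} is an identity.
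\end{rem}

\begin{rem}
We do not decide whether $m^*(\mu_c)=0$. In three dimensions we prove the statement about the measures, but not the analogue of Theorem~\ref{t:dyn}.
\end{rem}

\subsection{Organisation of the paper}
Sections~\ref{s:ising} and~\ref{s:torus} deal with equilibrium measures in finite volume. In Section~\ref{s:ising} we prove an inequality for the Ising model, and in Section~\ref{s:torus} we deduce \eqref{e:key} and Theorem~\ref{t:static}. The next two sections are deterministic. Section~\ref{s:apriori} contains the a priori estimates, and Section~\ref{s:max} the comparison principle and the maximal solution. Theorem~\ref{t:dyn} is proved in Section~\ref{s:phases}. Appendix~\ref{s:heat} lists the bounds on heat potentials that we use.

\subsection{Notation}
We write $\av{x} = (1+|x|^2)^{1/2}$ for a point $x$, and $B(x,r)$ for a Euclidean ball. For $z=(t,x)$ we set $Q_r(z) = (t-r^2,t] \times B(x,r)$. H\"older norms of functions of $z$ refer to the parabolic distance. In Sections~\ref{s:ising} and~\ref{s:torus}, angle brackets denote expectations, and $\av{F;G} = \av{FG} - \av{F}\av{G}$. The symbol $\ls$ hides a constant that may depend on $\la$ and on the exponents involved.

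\section{A differential inequality for the Ising model}
\label{s:ising}

This section contains the combinatorial input of the paper. Let $\Lambda$ be a finite set, and let $J_{uv} = J_{vu} \ge 0$ be couplings that are invariant under a group acting transitively on $\Lambda$. For $S \subseteq \Lambda$ and $b \ge 0$, let $\av{\cdot}_{S,b}$ be the expectation for the measure on $\{\pm1\}^S$ with weight
$$
\exp\Big( \sum_{\{u,v\} \subseteq S} J_{uv} \si_u \si_v + b \sum_{u \in S} \si_u \Big).
$$
We drop $S$ from the notation when $S=\Lambda$. Fix $o \in \Lambda$, and set
$$
m = \av{\si_o}_b, \qquad \chi(b) = \sum_{z \in \Lambda} \av{\si_o ; \si_z}_b .
$$

\begin{thm}[Inequality for the Ising model]
\label{t:ising}
For every $b>0$,
\begin{equation}
\label{e:ising}
1 - m^2 - \frac{\chi(b)}{\chi(0)} \ \le\ m \sum_{\{u,v\}} J_{uv} \av{\si_o ; \si_u \si_v}_b .
\end{equation}
\end{thm}

We use the random current representation. Add a ghost vertex $\g$, with $\si_\g = 1$ and $J_{u\g} = b$. A \emph{current} $\bn$ assigns a non-negative integer to each edge, and has weight $w(\bn) = \prod_e J_e^{\bn_e}/\bn_e!$. Its set of \emph{sources} $\dr \bn$ consists of the vertices $u$ for which $\sum_v \bn_{uv}$ is odd. We write $xy$ for the symmetric difference $\{x\} \triangle \{y\}$. If $Z(A) = \sum_{\dr \bn = A} w(\bn)$ and $|A|$ is even, then $\av{\prod_{u \in A} \si_u}_b = Z(A)/Z(\emptyset)$.

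The \emph{switching lemma} \cite{GHS}, in the form of \cite[Lemma~2.2]{ADS}, is the following statement. Let $\bn_1$ range over the currents on a finite graph, and $\bn_2$ over the currents on a subgraph $G'$ that contains $x$ and $y$. Then, for every function $F$ of $\bn_1+\bn_2$,
\begin{equation}
\label{e:switch}
\sum_{\substack{\dr \bn_1 = A \\ \dr \bn_2 = xy}} w(\bn_1) w(\bn_2) F = \sum_{\substack{\dr \bn_1 = A \triangle xy \\ \dr \bn_2 = \emptyset}} w(\bn_1) w(\bn_2) F \, \1\{ x \lr y \text{ in } G' \}.
\end{equation}
Here $x \lr y$ in $G'$ means that $x$ and $y$ are joined by edges of $G'$ on which $\bn_1+\bn_2>0$.

We first recall a version of the inequality of Simon \cite{Simon} and Lieb \cite{Lieb} in which the second point is allowed to lie in $S$. For $o \in S \subseteq \Lambda$, let
$$
\phi(S) = \sum_{u \in S,\, v \notin S} \av{\si_o \si_u}_{S,0} \, J_{uv} .
$$

\begin{lem}[Simon--Lieb inequality]
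\label{l:SL}
If $o \in S \subseteq \Lambda$, then
\begin{equation}
\label{e:SL}
\chi(0) \le \sum_{z \in S} \av{\si_o \si_z}_{S,0} + \phi(S)\, \chi(0).
\end{equation}
\end{lem}

\begin{proof}
There is no ghost in this proof. Let $\bn_1$ be a current on $\Lambda$ and $\bn_2$ a current on $S$. Sums are weighted by $w(\bn_1)w(\bn_2)$ and divided by the two partition functions. By \eqref{e:switch},
$$
\av{\si_o\si_z}_0 - \1_{z \in S} \av{\si_o\si_z}_{S,0} = \sum_{\dr \bn_1 = oz,\ \dr \bn_2 = \emptyset} \1\{ o \nlr z \text{ in } S\}.
$$
On the event in this sum, the cluster of $o$ in $S$ contains exactly one source of $\bn_1$. Hence $\bn_1$ is odd on some edge that leaves this cluster, and such an edge must leave $S$. The indicator is therefore at most $\sum_{u \in S, v \notin S} (\bn_1)_{uv} \1\{o \lr u \text{ in } S\}$.

Now lower $(\bn_1)_{uv}$ by one. This replaces the factor $(\bn_1)_{uv}$ by $J_{uv}$, changes the sources to $oz \triangle uv$, and does not affect connections in $S$. A second use of \eqref{e:switch} gives the upper bound
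$$
\sum_{u \in S,\, v \notin S} \av{\si_o\si_u}_{S,0} \, J_{uv} \, \av{\si_v \si_z}_0 .
$$
We sum over $z$, using that $\sum_z \av{\si_v\si_z}_0 = \chi(0)$ for every $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ising}]
Both currents now live on $\Lambda \cup \{\g\}$. For an event $\mathcal E$ determined by $\bn_1+\bn_2$, we write
$$
[A ; \mathcal E] = \frac{1}{Z(\emptyset)^2} \sum_{\dr \bn_1 = A,\ \dr \bn_2 = \emptyset} w(\bn_1) w(\bn_2) \1_{\mathcal E}.
$$
Let $\sS$ be the set of vertices that are not connected to $\g$. Then $P(S) = [\emptyset ; \sS = S]$ is a probability on the subsets of $\Lambda$. We will average \eqref{e:SL} with respect to $P$.

\medskip

\noindent\emph{Step 1.} The event $\sS = S$ forces the currents to vanish on the edges that leave $S$, and imposes nothing on the edges inside $S$. The sum therefore factorises, and
\begin{equation}
\label{e:factor}
[ou ; \sS = S] = \av{\si_o\si_u}_{S,0} \, P(S) \qquad (o,u \in S).
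\end{equation}
By \eqref{e:switch}, we have $m^2 = [\emptyset ; o \lr \g]$ and $\av{\si_o;\si_z}_b = [oz ; z \nlr \g]$. In the last expression $o$ and $z$ are connected, so both belong to $\sS$. It follows that
\begin{equation}
\label{e:step1}
\sum_{S \ni o} P(S) = 1 - m^2, \qquad \sum_{S \ni o} P(S) \sum_{z \in S} \av{\si_o\si_z}_{S,0} = \chi(b).
\end{equation}

\medskip

\noindent\emph{Step 2.} Following \cite{DCT}, we show that
\begin{equation}
\label{e:step2}
\sum_{S \ni o} P(S) \, \phi(S) \le m \sum_{\{u,v\}} J_{uv} \av{\si_o ; \si_u\si_v}_b .
\end{equation}
By \eqref{e:switch}, $\av{\si_o;\si_u\si_v}_b = [o\g \triangle uv ; o \nlr \g]$. Let $\sC$ be the cluster of $o$. It contains an even number of sources, so on the event $o \nlr \g$ it contains exactly one of $u$ and $v$. Suppose that it contains $u$, and let $C \subseteq \Lambda$ be such that $o,u \in C$ and $v \notin C$. Given $\sC = C$, the currents on $(\Lambda \setminus C) \cup \{\g\}$ are unconstrained. Hence
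\begin{align*}
[o\g \triangle uv ; \sC = C] &= \av{\si_v}_{\Lambda \setminus C, b} \, [ou ; \sC = C], \\
[ou ; \sC = C,\ v \lr \g] &= \av{\si_v}_{\Lambda \setminus C, b}^2 \, [ou ; \sC = C],
\end{align*}
where the second line uses \eqref{e:switch} outside $C$. By the Griffiths inequality, $\av{\si_v}_{\Lambda \setminus C,b} \le m$. Summing over $C$ and over the two possible roles of $u$ and $v$, we obtain
$$
m \av{\si_o;\si_u\si_v}_b \ge [ou ; o \nlr \g,\ v \lr \g] + [ov ; o \nlr \g,\ u \lr \g].
$$
By \eqref{e:factor}, the first term on the right is the sum of $P(S) \av{\si_o\si_u}_{S,0}$ over the sets $S$ that contain $o$ and $u$ but not $v$. The second term is symmetric. Multiplying by $J_{uv}$ and summing over the edges gives \eqref{e:step2}.

\medskip

\noindent\emph{Step 3.} Multiply \eqref{e:SL} by $P(S)/\chi(0)$ and sum over $S \ni o$. In view of \eqref{e:step1} and \eqref{e:step2}, the result is \eqref{e:ising}.
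\end{proof}

\section{The magnetisation on the torus}
\label{s:torus}

We now pass from Ising spins to the lattice $\ph^4$ model, and from there to the continuum. Let $T$ be a finite set with a marked point $0$, and let $K_{xy} \ge 0$ be symmetric couplings that are invariant under a transitive group. For $g>0$, $a \in \R$ and $b \ge 0$, let $\av{\cdot}_b$ be the expectation for the measure on $\R^T$ with density proportional to
$$
\exp \Big( \sum_{\{x,y\}} K_{xy} \ph_x \ph_y - \sum_x \Big[ \frac g4 \ph_x^4 + \frac a2 \ph_x^2 - b \ph_x \Big] \Big).
$$

\begin{prop}[Inequality for the lattice $\ph^4$ model]
\label{p:phi4}
For every $b>0$,
\begin{equation}
\label{e:phi4}
1 - \frac{\sum_x \av{\ph_0 ; \ph_x}_b}{\sum_x \av{\ph_0 \ph_x}_0} \ \le\ \frac{3g}{2} \, \av{\ph_0}_b \sum_x \av{\ph_0 ; \ph_x^2}_b .
\end{equation}
\end{prop}

\begin{proof}
Let $\Lambda = T \times \{1,\ldots,N\}$ and $c = (3gN^3)^{-1/4}$, and set $\ph_x = c \sum_i \si_{(x,i)}$. We give the coupling $N^{-1} - ac^2$ to each pair of spins over the same point of $T$. We give the coupling $c^2 K_{xy}$ to each pair over two distinct points $x,y$, and we let the field be $cb$. For large $N$ the couplings are non-negative, and they are invariant under a transitive group. Up to an additive constant, $H := \sum_{\{u,v\}} J_{uv} \si_u\si_v$ is equal to
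\begin{equation}
\label{e:H}
\frac{1}{2Nc^2} \sum_x \ph_x^2 - \frac a2 \sum_x \ph_x^2 + \sum_{\{x,y\}} K_{xy} \ph_x \ph_y .
\end{equation}
By the theorem of Simon and Griffiths \cite{SG}, the law of $(\ph_x)_{x \in T}$ converges as $N \to \infty$, together with all its moments, to the measure that defines $\av{\cdot}_b$. The quartic term arises as follows. If $s = \ph_x/(Nc)$, then the entropy of a block is $-N(s^2/2 + s^4/12 + \cdots)$ up to a constant. The first term in \eqref{e:H} cancels $Ns^2/2$, and $Ns^4/12 = g\ph_x^4/4$.

We apply Theorem~\ref{t:ising} with $o = (0,1)$. The spins in a block are exchangeable, so $\si_o$ can be replaced by $\ph_0/(Nc)$ in each term of \eqref{e:ising}. Since $Nc \to \infty$, we have $m \to 0$. The ratio of the two susceptibilities converges to the ratio in \eqref{e:phi4}. The right-hand side of \eqref{e:ising} equals
$$
\frac{\av{\ph_0} \av{\ph_0 ; H}}{(Nc)^2} = \frac{1}{2N^3c^4} \, \av{\ph_0} \sum_x \av{\ph_0;\ph_x^2} + O\big( (Nc)^{-2} \big),
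$$
where the expectations refer to the Ising model. As $N^3c^4 = 1/(3g)$, this proves \eqref{e:phi4}.
\end{proof}

We will combine \eqref{e:phi4} with three classical correlation inequalities, which hold for the lattice $\ph^4$ model by \cite{SG}. For $b \ge 0$, the Griffiths inequality says that any two monomials in $\ph$ are non-negatively correlated. The GHS inequality says that the third cumulants of $\ph$ are non-positive. For $b=0$, the Lebowitz inequality says that the fourth cumulants are non-positive.

\begin{prop}[Inequalities in the continuum]
\label{p:cont}
Let $d \in \{2,3\}$, $L \ge 1$, $h>0$ and $\mu<\mu'$, and write $M = M_L(\mu,h)$. Then
\begin{gather}
M \le h \chi_L(\mu), \label{e:c1} \\
\chi_L(\mu') \le \chi_L(\mu) \le \chi_L(\mu') \big( 1 + (\mu'-\mu) \chi_L(\mu) \big), \label{e:c2} \\
h \chi_L(\mu') \Big( \mu' - \mu - \frac{3\la}{2} M^2 \Big) \le (\mu'-\mu) M, \label{e:c3} \\
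\chi_L(\mu) \big( h - \la M^3 \big) \le M. \label{e:c4}
\end{gather}
\end{prop}

\begin{proof}
\emph{Step 1.} We first prove the four inequalities for the lattice measure \eqref{e:lattice}. Let $M(\mu,h)$ and $\chi(\mu)$ be its magnetisation and its zero-field susceptibility. This measure has the form considered above, with $g = \eps^d \la$ and $b = \eps^d h$. Since $C_\eps$ does not depend on $\mu$,
$$
\dr_h M = \eps^d \sum_x \av{\ph_0;\ph_x}, \qquad -\dr_\mu M = \frac{\eps^d}{2} \sum_x \av{\ph_0;\ph_x^2}.
$$
Thus \eqref{e:phi4} is exactly \eqref{e:key}.

By the GHS inequality, $M$ is concave in $h \ge 0$. Since $M(\mu,0)=0$, we get $\dr_h M \le M/h \le \chi$, and in particular \eqref{e:c1}. By the Griffiths inequality, $M$ and $\chi$ are non-increasing in $\mu$. The Lebowitz inequality at $h=0$ gives $\av{\ph_0\ph_y;\ph_x^2} \le 2 \av{\ph_0\ph_x}\av{\ph_x\ph_y}$, hence $-\dr_\mu \chi \le \chi^2$. Integrating the derivative of $1/\chi$ gives \eqref{e:c2}.

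For $s \in [\mu,\mu']$, inequality \eqref{e:key} and these monotonicity properties yield
$$
-\frac{3\la}{2} \, \dr_s \big( M(s,h)^2 \big) \ge 1 - \frac{M(s,h)}{h \chi(s)} \ge 1 - \frac{M(\mu,h)}{h \chi(\mu')}.
$$
We integrate over $s$ and drop the term $M(\mu',h)^2$ to obtain \eqref{e:c3}.

Finally, the GHS inequality with two coinciding points reads $\av{\ph_0;\ph_x^2} \le 2 M \av{\ph_0;\ph_x}$, so that $-\dr_\mu M \le M \dr_h M$. Inserting this in \eqref{e:key}, we find that $(\chi^{-1} + 3\la M^2) \dr_h M \ge 1$. Integration over $h$ gives \eqref{e:c4}.

\medskip

\noindent\emph{Step 2.} It remains to let $\eps$ tend to zero at fixed $L$. Let $\Phi_\eps = \eps^d \sum_x \ph_x$. At $h=0$, this variable converges in law to $\Phi$. The Lebowitz inequality gives $\av{\Phi_\eps^4} \le 3 \av{\Phi_\eps^2}^2$. By the Paley--Zygmund inequality, the event $\Phi_\eps^2 \ge \av{\Phi_\eps^2}/2$ then has probability at least $1/12$. Tightness thus forces $\av{\Phi_\eps^2}$ to be bounded.

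By the GHS inequality and symmetry, $\log \av{e^{t \Phi_\eps}} \le t^2 \av{\Phi_\eps^2}/2$ for every real $t$. Hence $\Phi_\eps^2$, $e^{h\Phi_\eps}$ and $\Phi_\eps e^{h\Phi_\eps}$ are uniformly integrable. The lattice magnetisation and susceptibility therefore converge to $M_L(\mu,h)$ and $\chi_L(\mu)$, and the inequalities pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:static}]
If $\mu>\mu_c$, then $\limsup_L \chi_L(\mu) < \infty$ by the first inequality in \eqref{e:c2}, and $m^*(\mu) = 0$ by \eqref{e:c1}.

If $\mu<\mu_c$, then $\limsup_L \chi_L(\mu) = \infty$, and the second inequality in \eqref{e:c2} shows that $\limsup_L \chi_L(\mu_c) \ge (\mu_c-\mu)^{-1}$. Letting $\mu$ increase to $\mu_c$, we find a sequence $L_j \to \infty$ such that $\chi_{L_j}(\mu_c) \to \infty$.

Fix $\mu<\mu_c$ and $h>0$, and let $M_j = M_{L_j}(\mu,h)$. By \eqref{e:c3} with $\mu' = \mu_c$,
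$$
\frac{3\la}{2} M_j^2 \ge (\mu_c - \mu) \Big( 1 - \frac{M_j}{h \chi_{L_j}(\mu_c)} \Big).
$$
Every finite accumulation point $\bar M$ of $(M_j)$ thus satisfies $3\la \bar M^2 \ge 2(\mu_c-\mu)$. Since $h>0$ is arbitrary, \eqref{e:beta} follows. The same reasoning applied to \eqref{e:c4} at $\mu = \mu_c$ gives \eqref{e:delta}.
\end{proof}

\section{A priori estimates}
\label{s:apriori}

From now on $d=2$. Once the Gaussian part has been subtracted from $X$, the remainder solves an equation of the form
\begin{equation}
\label{e:Y}
\dr_t Y - \Delta Y = -\la Y^3 + \sum_{k=0}^2 a_k Y^k,
\end{equation}
in which the $a_k$ are distributions. In this section we bound $Y$ locally in terms of the $a_k$ alone.

It is convenient to write $a_k = b_k + \dv c_k$, where $b_k$ and $c_k$ are measurable functions on $\R \times \R^2$ with values in $\R$ and $\R^2$. For $\ba = (b_k,c_k)_{0 \le k \le 2}$ and $z = (t,x)$, we set
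$$
\|\ba\|_z = 1 + \sum_{k=0}^2 \, \sup_{t-4 < s \le t} \Big( \|b_k(s)\|_{L^\infty(B(x,2))} + \|c_k(s)\|_{C^{1/2}(B(x,2))} \Big).
$$
We only consider coefficients for which this is finite for every $z$.

\begin{defi}
An \emph{entire solution} for $\ba$ is a function $Y$ on $\R \times \R^2$ such that $Y$ and its spatial gradient $\na Y$ are continuous, and \eqref{e:Y} holds in the sense of distributions with
$$
a_k Y^k := b_k Y^k - c_k \cdot \na (Y^k) + \dv (c_k Y^k).
$$
No growth condition is imposed.
\end{defi}

\begin{thm}[Local a priori estimate]
\label{t:apriori}
There exist $\kappa \ge 1$ and $C<\infty$, depending only on $\la$, such that every entire solution $Y$ for $\ba$ satisfies, for every $z$,
$$
\|Y\|_{C^{1/4}(Q_1(z))} + \|\na Y\|_{C^{1/4}(Q_1(z))} \le C \|\ba\|_z^{\kappa}.
$$
\end{thm}

\begin{proof}
We may take $z=0$. We write $K = \|\ba\|_0$ and $Q_r = Q_r(0)$.

\medskip

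\noindent\emph{Step 1.} We begin with the $L^p$ energy estimate of \cite[Sections~6 and~7]{MW}, here with a compactly supported weight. Let $\theta$ be a smooth function with values in $[0,1]$, equal to $1$ on $B(0,7/4)$ and supported in $B(0,15/8)$. For an even integer $p \ge 2$, let $w = \theta^{p+2}$ and
$$
I = \int w Y^p, \qquad A = \int w Y^{p-2} |\na Y|^2, \qquad B = \int w Y^{p+2}.
$$
These are functions of $t \in (-4,0]$. We test \eqref{e:Y} against $wY^{p-1}$. This is justified by mollifying in space, since locally $Y$ is bounded in $C^1$ and $\dr_t Y$ is the sum of a bounded function and the divergence of a bounded field. We find that $I$ is Lipschitz, and that
\begin{equation}
\label{e:energy}
\frac1p I' + (p-1) A + \la B = - \int Y^{p-1} \na Y \cdot \na w + \sum_{k=0}^2 \int \big( b_k F_k - c_k \cdot \na F_k \big),
\end{equation}
where $F_k = w Y^{p-1+k}$. By the Cauchy--Schwarz and H\"older inequalities,
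$$
\Big| \int Y^{p-1} \na Y \cdot \na w \Big| \ls A^{1/2} \Big( \int \theta^p Y^p \Big)^{1/2} \ls A^{1/2} B^{\frac{p}{2(p+2)}}.
$$
Since $k \le 2$, we also have $\|F_k\|_{L^1} \ls 1 + B^{\frac{p+1}{p+2}}$ and
$$
\|\na F_k\|_{L^1} \ls \int w |Y|^{p-2+k} |\na Y| + \int \theta^{p+1} |Y|^{p-1+k} \ls 1 + A + B.
$$

Let $c_k^\ell$ be the spatial mollification of $c_k$ at scale $\ell \le 1/8$. On the support of $\theta$, we have $|c_k - c_k^\ell| \ls K \ell^{1/2}$ and $|\dv c_k^\ell| \ls K \ell^{-1/2}$. After an integration by parts in the term containing $c_k^\ell$, we see that the $k$-th term of the sum in \eqref{e:energy} is at most a constant times
$$
K \ell^{-1/2} \big( 1 + B^{\frac{p+1}{p+2}} \big) + K \ell^{1/2} (1 + A + B).
$$
We choose $\ell = (\delta/K)^2$, with $\delta>0$ small in terms of $p$ and $\la$. Young's inequality then gives
\begin{equation}
\label{e:ode}
I' + c_p (A+B) \ls K^{2(p+2)}
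\end{equation}
for some $c_p>0$.

Moreover $I^{1+2/p} \ls B$. Hence $I'$ is bounded above by a negative multiple of $I^{1+2/p}$ whenever $I$ exceeds a large multiple of $K^{2p}$. It follows that $I(t) \ls K^{2p} + (t+4)^{-p/2}$, whatever the size of $I$ near $t=-4$. Integrating \eqref{e:ode} for $p=2$ as well, we conclude that
\begin{equation}
\label{e:Lp}
\|Y\|_{L^p(Q_{7/4})} \ls K^2 \quad \text{for every } p<\infty, \qquad \|\na Y\|_{L^2(Q_{7/4})} \ls K^4 .
\end{equation}

\medskip

\noindent\emph{Step 2.} We improve \eqref{e:Lp} by parabolic regularity. Let $1 \le r' < r \le 7/4$. Let $\zeta$ be a smooth cutoff function that equals $1$ on $Q_{r'}$ and vanishes near the parabolic boundary of $Q_r$. Then $W = \zeta Y$ solves $\dr_t W - \Delta W = G + \dv F$, where $F = \zeta \sum_k c_k Y^k$ and $G$ are supported in $Q_r$ and satisfy
$$
|F| \ls K (1 + Y^2), \qquad |G| \ls K \big( 1 + |Y|^3 + (1+|Y|) |\na Y| \big).
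$$
Say that a norm is \emph{controlled} if it is bounded by a constant times a fixed power of $K$. By \eqref{e:Lp}, $F$ is controlled in every $L^p$ with $p<\infty$. If $\na Y$ is controlled in $L^q(Q_r)$, then $G$ is controlled in $L^{q_1}$ for every $q_1<q$. By Lemma~\ref{l:heat}(1), $\na Y$ is then controlled in $L^{q_2}(Q_{r'})$ for every finite $q_2 > q$ such that $1/q - 1/q_2 < 1/4$.

On three successively smaller cylinders, we pass in this way from $q=2$ to $q=3$, $6$ and $12$. Now $F$ and $G$ are controlled in $L^{10}$, so by Lemma~\ref{l:heat}(2), $Y$ is controlled in $C^{1/2}$ on a fourth cylinder. After one more cutoff, $F$ is controlled in $C^{1/2}$ in space, uniformly in time. Lemma~\ref{l:heat}(3) then controls $\na Y$ in $C^{1/4}(Q_1)$.
\end{proof}

\begin{cor}[Compactness]
\label{c:compact}
Let $\ba_j$ converge to $\ba$ in $L^1_{\mathrm{loc}}$, with $\sup_j \|\ba_j\|_z < \infty$ for every $z$, and let $Y_j$ be an entire solution for $\ba_j$. Then a subsequence of $(Y_j)$ converges locally uniformly, together with its gradient, to an entire solution for $\ba$.
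\end{cor}

\begin{proof}
Theorem~\ref{t:apriori} and the Arzel\`a--Ascoli theorem give the subsequence. Each term of \eqref{e:Y} then converges in the sense of distributions.
\end{proof}

\section{The maximal solution in the plane}
\label{s:max}

Entire solutions need not be unique, but under a mild growth condition there is a largest one. We say that $\ba$ is \emph{tempered} if $\sup_z \av{z}^{-\eta} \|\ba\|_z < \infty$ for every $\eta>0$.

\begin{thm}[Maximal solution]
\label{t:max}
For every tempered $\ba$, there is an entire solution $Y^+[\ba]$ such that $Y \le Y^+[\ba]$ for every entire solution $Y$ for $\ba$. It has the following properties.
\begin{enumerate}
\item It is a measurable function of $\ba$, and its value at time $t$ depends only on the restriction of $\ba$ to $(-\infty,t] \times \R^2$.
\item The map $\ba \mapsto Y^+[\ba]$ commutes with time shifts and with isometries of the plane.
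\item If tempered coefficients $\ba_j$ converge to $\ba$ as in Corollary~\ref{c:compact}, then for every $z$,
$$
\limsup_{j \to \infty} Y^+[\ba_j](z) \le Y^+[\ba](z).
$$
\end{enumerate}
\end{thm}

The main ingredient is a comparison principle. Its proof is the iteration over a scale of weights from \cite[Section~9]{MW}, applied to the positive part of a difference of solutions. The exponent $\kappa$ is that of Theorem~\ref{t:apriori}.

\begin{prop}[Comparison principle]
\label{p:comp}
Let $s<T$. Let $Y$ and $Y'$ be entire solutions for $\ba$ and $\ba'$, and suppose that $\ba = \ba'$ on $(s,T] \times \R^2$. Assume that
$$
\sup_{s \le t \le T} \ \sup_{x \in \R^2} \ \av{x}^{-\frac{1}{10\kappa}} \big( \|\ba\|_{(t,x)} + \|\ba'\|_{(t,x)} \big) < \infty .
$$
If $Y(s) \le Y'(s)$, then $Y \le Y'$ on $[s,T] \times \R^2$.
\end{prop}

\begin{proof}
Constants in this proof may depend on the supremum in the statement. By Theorem~\ref{t:apriori}, $Y$, $Y'$ and their gradients are $O(\av{x}^{1/10})$ on $[s,T] \times \R^2$. The difference $D = Y - Y'$ solves
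$$
\dr_t D - \Delta D = b D - c \cdot \na D + \dv (cD),
$$
where $c = c_1 + c_2 (Y+Y')$ and
$$
b = -\la (Y^2 + YY' + Y'^2) + b_1 + b_2 (Y+Y') - c_2 \cdot \na (Y+Y').
$$
In particular, $|b| + |c|^2 \ls \av{x}^{1/2}$.

For $\gamma \in [1,2]$, let $w_\gamma = e^{-\gamma \av{x}}$ and $I_\gamma = \int w_\gamma D_+^2$, where $D_+ = \max(D,0)$. Testing against $w_\gamma D_+$ gives
$$
\frac12 I_\gamma' + \int w_\gamma |\na D_+|^2 = - \int D_+ \na D_+ \cdot \na w_\gamma + \int w_\gamma b D_+^2 - \int c \cdot \na (w_\gamma D_+^2).
$$
Since $|\na w_\gamma| \le 2 w_\gamma$, the terms containing $\na D_+$ can be absorbed on the left, and $I_\gamma' \ls \int \av{x}^{1/2} w_\gamma D_+^2$. We pay for the unbounded factor by changing the weight: if $1 \le \gamma' < \gamma$, then $\av{x}^{1/2} w_\gamma \le (\gamma - \gamma')^{-1/2} w_{\gamma'}$. As $I_\gamma(s) = 0$, we obtain
$$
I_\gamma(t) \le \frac{C}{(\gamma-\gamma')^{1/2}} \int_s^t I_{\gamma'}(u) \, \d u ,
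$$
with $C$ independent of $\gamma$ and $\gamma'$. Going from $\gamma = 2$ to $\gamma = 1$ in $n$ equal steps yields
$$
I_2(t) \le \frac{\big( C \sqrt n \, (T-s) \big)^n}{n!} \, \sup_{[s,T]} I_1 .
$$
The supremum is finite and the prefactor tends to $0$, so $D_+ = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:max}]
Let $\eta = 1/(30\kappa)$, and for integers $n \ge 1$ let $g_n(x) = (n^2 + |x|^2)^{\eta/2}$. We start the equation from $g_n$ at time $-n$ and let $n$ tend to infinity.

\medskip

\noindent\emph{Step 1.} Let $\ba^n$ be equal to $\ba$ for $t>-n$. For $t \le -n$, let its component $b_0$ be $\la g_n^3 - \Delta g_n$, and let the other components vanish. We claim that there is a unique entire solution $Y^n$ for $\ba^n$ that equals $g_n$ for $t \le -n$. Since $\|\ba^n\|_{(t,x)} = O(\av{x}^{3\eta})$ locally uniformly in $t$, uniqueness follows from Proposition~\ref{p:comp}.

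For existence, let $\theta_j = \theta(\cdot/j)$, with $\theta$ as in the previous section. Replace $g_n$ by $\theta_j g_n$. For $t>-n$, replace $b_k$ by $\theta_j b_k$, and replace $c_k$ by the spatial mollification of $\theta_j c_k$ at scale $1/j$. The resulting $a_k$ are bounded functions on bounded time intervals. Picard iteration in the space of bounded $C^1$ functions gives a local solution started from $\theta_j g_n$ at time $-n$. This solution is global, because large positive constants are supersolutions and their negatives are subsolutions on any bounded time interval. Extended by $\theta_j g_n$ to earlier times, it is an entire solution for the modified coefficients.

By Corollary~\ref{c:compact} and uniqueness, these solutions converge as $j \to \infty$ to the desired $Y^n$. The construction also shows that $Y^n$ has property (1).

\medskip

\noindent\emph{Step 2.} Since $\ba$ is tempered, Theorem~\ref{t:apriori} gives a constant $C(\ba)$ such that every entire solution $Y$ for $\ba$ satisfies $|Y(z)| \le C(\ba) \av{z}^{\eta/2}$. For $n$ large in terms of $C(\ba)$, it follows that $Y(-n) \le g_n$. By Proposition~\ref{p:comp}, we then have $Y \le Y^n$ for all $t \ge -n$.

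For each $z$, we have $\ba^n = \ba$ on $Q_2(z)$ once $n$ is large. By Corollary~\ref{c:compact}, every subsequence of $(Y^n)$ has an accumulation point that is an entire solution for $\ba$. By the previous paragraph, this accumulation point dominates every entire solution for $\ba$. At most one entire solution can do so. Hence $Y^n$ converges, its limit $Y^+[\ba]$ is maximal, and it inherits property (1).

\medskip

\noindent\emph{Step 3.} Time shifts and isometries map entire solutions to entire solutions for the transformed coefficients, and they preserve the order. This gives (2). For (3), choose a subsequence along which $Y^+[\ba_j](z)$ tends to its upper limit. By Corollary~\ref{c:compact}, a further subsequence of $Y^+[\ba_j]$ converges to an entire solution for $\ba$, which lies below $Y^+[\ba]$.
\end{proof}

\section{Construction of the two phases}
\label{s:phases}

We now apply Theorem~\ref{t:max} to the coefficients generated by the noise. Let $\xi_\infty = \xi$ be a white noise on $\R \times \R^2$. For finite $L \ge 1$, let $\xi_L$ be the periodic extension of its restriction to $\R \times [-L/2,L/2)^2$. Let $Z_L$ be the stationary solution of
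$$
\dr_t Z_L = (\Delta - 1) Z_L + \sqrt2 \, \xi_L .
$$
Its Wick powers $Z_L^{:k:}$ are the limits of the Hermite polynomials of a radial spatial mollification of $Z_L$. For every $L$, the variance used in these polynomials is that of the mollified field $Z_\infty$. This matches the counterterm in \eqref{e:lattice}.

We use the following standard Gaussian estimates. They are proved for the process started at time $0$ in \cite[Theorem~5.1]{MW} and \cite[Section~2.3]{BDW}, and the same covariance computation applies to the stationary process; see also \cite[Section~3]{GH19}.

\begin{lem}[Wick powers]
\label{l:wick}
Let $k \le 3$ and $\alpha,\si,T>0$, and let $E$ be the space of continuous functions from $[-T,T]$ to $\cC^{-\alpha}$ with weight $\av{x}^{-\si}$. Every moment of $\|Z_L^{:k:}\|_E$ is bounded uniformly in $L \in [1,\infty]$. As $L \to \infty$, $Z_L^{:k:}$ converges in probability in $E$ to $Z_\infty^{:k:}$.
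\end{lem}

Formally, $X = Z_L + Y$ solves \eqref{e:X} with noise $\xi_L$ when $Y$ solves \eqref{e:Y} with
$$
a_2 = -3\la Z_L, \qquad a_1 = -3\la Z_L^{:2:} - 1 - \mu, \qquad a_0 = -\la Z_L^{:3:} - \mu Z_L + h .
$$
We set $b_k = (1-\Delta)^{-1} a_k$ and $c_k = -\na b_k$, and denote these coefficients by $\ba_{L,h}$. They are stationary in space and time, and adapted to the noise. The operator $(1-\Delta)^{-1}$ gains two derivatives, so Lemma~\ref{l:wick} with $\alpha = 1/2$ gives
\begin{equation}
\label{e:moments}
\sup_{L \in [1,\infty],\ h \in [0,1]} \ \sup_z \ \E \|\ba_{L,h}\|_z^p < \infty \qquad \text{for every } p<\infty .
\end{equation}
The same holds for any bounded range of $h$. By the Borel--Cantelli lemma, $\ba_{L,h}$ is almost surely tempered.

We recall how the Markov process is defined. Given $X(s)$, let $\tilde Z$ solve the linear equation above for $t \ge s$ with $\tilde Z(s) = X(s)$. Then $X = \tilde Z + v$, where $v$ is the mild solution, with $v(s)=0$, of \eqref{e:Y} with coefficients built from the Wick powers of $\tilde Z$.

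In the plane, with $h=0$, the function $v$ exists and is unique among H\"older continuous functions of polynomial growth. See \cite[Theorem~1.1]{MW}, and \cite[Section~2]{BDW} for the present state space. On the torus, the process is defined for every $h$, and $\nu_{L,\mu,h}$ is invariant \cite{dPD,TW}. In both cases, for $t>s$, $v$ is continuous in time with values in $C^{\beta}_{\mathrm{loc}}$ for some $\beta>1$.

\begin{lem}[Invariant measures and entire solutions]
\label{l:link}
(1) Let $\nu$ be an invariant measure, either on the torus of side $L$, or in the plane with $L=\infty$ and $h=0$. Then one can define, jointly with the noise, an entire solution $Y$ for $\ba_{L,h}$ such that $Z_L(0) + Y(0)$ has law $\nu$.

(2) The process $X^+ = Z_\infty + Y^+[\ba_{\infty,0}]$ is a stationary solution of \eqref{e:X} with $h=0$.
\end{lem}

\begin{proof}
The function $R(t) = \tilde Z(t) - Z_L(t) = e^{(t-s)(\Delta-1)} (X(s) - Z_L(s))$ is smooth for $t>s$. The binomial identity for Hermite polynomials gives
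$$
\tilde Z^{:n:} = \sum_{k=0}^n \binom nk Z_L^{:k:} R^{n-k}.
$$
Hence, for $t>s$, the function $v$ solves the equation built from $\tilde Z$ if and only if $Y = v + R = X - Z_L$ solves \eqref{e:Y} with coefficients $\ba_{L,h}$. The products in the two formulations agree, as one sees by mollifying the $a_k$.

For (1), start the process from $\nu$. The pair formed by the process and the noise is stationary, so it can be extended to all $t \in \R$ by Kolmogorov's theorem. The observation above, applied with $s \to -\infty$, shows that $X - Z_L$ is an entire solution.

For (2), write $Y^+ = Y^+[\ba_{\infty,0}]$. By Theorem~\ref{t:max}, $X^+$ is stationary and adapted, so $X^+(0)$ is independent of the noise at positive times. By Theorem~\ref{t:apriori}, $Y^+$ and $\na Y^+$ grow more slowly than any positive power of $\av{x}$, locally uniformly in time. Thus $X^+(0)$ lies in the state space. The function $v(t) = Y^+(t) - e^{t(\Delta-1)} Y^+(0)$ obeys the same bounds and solves the equation built from $\tilde Z$ in the sense of distributions. It is therefore a mild solution in the uniqueness class.
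\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dyn}]
Let $\nu^+$ be the law of $X^+(0)$. It is invariant by Lemma~\ref{l:link}(2).

\medskip

\noindent\emph{Step 1.} By Theorem~\ref{t:max}, $X^+$ is a measurable function of $\xi$ that commutes with time shifts and with isometries. White noise is invariant under these maps, and it is mixing under translations in time or in space. The same is then true of $X^+$. This proves (1) for $\nu^+$. The equation with $h=0$ is symmetric under $(X,\xi) \mapsto (-X,-\xi)$, so $\nu^-$ is also invariant and satisfies (1).

If $\nu$ is invariant, let $Y$ be given by Lemma~\ref{l:link}(1). Then $Y \le Y^+[\ba_{\infty,0}]$, and hence $\nu \preceq \nu^+$. Applying this to the image of $\nu$ under $\ph \mapsto -\ph$ gives $\nu^- \preceq \nu$. This proves (2).

\medskip

\noindent\emph{Step 2.} Let $W_{L,h}$ be the value of $Y^+[\ba_{L,h}]$ at the origin of $\R \times \R^2$. By Theorem~\ref{t:apriori} and \eqref{e:moments}, these random variables are bounded in $L^2$, uniformly in $L$ and $h \le 1$. Since $Z_\infty$ is centred and $X^+$ is stationary in space, the mean of $\nu^+$ is the constant $m^+(\mu) = \E W_{\infty,0}$.

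Let $L$ be finite, and let $Y$ be the entire solution associated with $\nu_{L,\mu,h}$ by Lemma~\ref{l:link}(1). Take a test function $f \ge 0$ with $\int f = 1$. The measure $\nu_{L,\mu,h}$ is translation invariant and $Z_L$ is centred, so
\begin{equation}
\label{e:torusbound}
M_L(\mu,h) = \E \int f \, Y(0) \le \E \int f \, Y^+[\ba_{L,h}](0) = \E W_{L,h}.
\end{equation}

\medskip

\noindent\emph{Step 3.} By the definition of $m^*$, we can choose $h_j \downarrow 0$ and $L_j \to \infty$ such that $M_{L_j}(\mu,h_j) \to m^*(\mu)$. By Lemma~\ref{l:wick}, after passing to a subsequence, $\ba_{L_j,h_j}$ converges almost surely to $\ba_{\infty,0}$ in the sense of Corollary~\ref{c:compact}. Theorem~\ref{t:max}(3) then gives $\limsup_j W_{L_j,h_j} \le W_{\infty,0}$ almost surely. These variables are uniformly integrable, so \eqref{e:torusbound} and Fatou's lemma yield
$$
m^*(\mu) \le \limsup_{j \to \infty} \E W_{L_j,h_j} \le \E W_{\infty,0} = m^+(\mu).
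$$
Combined with \eqref{e:beta}, this proves (3).
\end{proof}

\appendix

\section{Heat potentials}
\label{s:heat}

The following estimates are classical, see \cite[Chapter~IV]{LSU}. All norms are taken on $(-4,0] \times \R^2$.

\begin{lem}
\label{l:heat}
Let $F$ and $G$ be bounded and supported in $Q_2(0)$, and let
$$
W(t) = \int_{-4}^t e^{(t-s)\Delta} \big( G(s) + \dv F(s) \big) \, \d s .
$$
\begin{enumerate}
\item If $1 < r \le q < \infty$ and $1/r - 1/q < 1/4$, then $\|\na W\|_{L^q} \ls \|G\|_{L^r} + \|F\|_{L^q}$.
\item $\|W\|_{C^{1/2}} \ls \|G\|_{L^{10}} + \|F\|_{L^{10}}$.
\item $\|\na W\|_{C^{1/4}} \ls \|G\|_{L^{10}} + \sup_t \|F(t)\|_{C^{1/2}}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gamma$ be the heat kernel. On a bounded time interval, $\na \Gamma$ belongs to $L^s$ for every $s<4/3$. Young's inequality therefore gives the bound on the contribution of $G$ in (1). The bound on the contribution of $F$ is the parabolic Calder\'on--Zygmund estimate.

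On a bounded time interval, $\Gamma$ and $\na\Gamma$ belong to $L^{10/9}$. By scaling, their increments over a parabolic distance $\ell \le 1$ have norm $O(\ell^{3/5})$ in this space. H\"older's inequality then gives (2), and the bound on the contribution of $G$ in (3).

For the contribution of $F$ in (3), we use that for $t \le 4$,
$$
\|\na^2 e^{t\Delta} f\|_{L^\infty} \ls t^{-3/4} \|f\|_{C^{1/2}}, \qquad \|\na^2 e^{t\Delta} f\|_{C^{1/4}} \ls t^{-7/8} \|f\|_{C^{1/2}} .
$$
Both powers of $t$ are integrable, which gives the regularity in space. The regularity in time follows from these bounds and from $\|(e^{\tau\Delta} - 1) f\|_{L^\infty} \ls \tau^{1/8} \|f\|_{C^{1/4}}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABF} M.~Aizenman, D.~J. Barsky, R.~Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47 (1987), 343--374.

\bibitem{ADS} M.~Aizenman, H.~Duminil-Copin, V.~Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} 334 (2015), 719--742.

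\bibitem{AG} M.~Aizenman, R.~Graham. On the renormalized coupling constant and the susceptibility in $\phi^4_4$ field theory and the Ising model in four dimensions. \emph{Nuclear Phys. B} 225 (1983), 261--288.

\bibitem{BDW} R.~Bauerschmidt, B.~Dagallier, H.~Weber. Holley--Stroock uniqueness method for the $\varphi^4_2$ dynamics. arXiv:2504.08606 (2025).

\bibitem{BFS} D.~Brydges, J.~Fr\"ohlich, A.~Sokal. A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories. \emph{Comm. Math. Phys.} 91 (1983), 141--186.

\bibitem{CGW} A.~Chandra, T.~S. Gunaratnam, H.~Weber. Phase transitions for $\phi^4_3$. \emph{Comm. Math. Phys.} 392 (2022), 691--782.

\bibitem{dPD} G.~Da Prato, A.~Debussche. Strong solutions to the stochastic quantization equations. \emph{Ann. Probab.} 31 (2003), 1900--1916.

\bibitem{DHYZ} P.~Duch, M.~Hairer, J.~Yi, W.~Zhao. Ergodicity of infinite volume $\Phi^4_3$ at high temperature. arXiv:2508.07776 (2025).

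\bibitem{DCT} H.~Duminil-Copin, V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343 (2016), 725--745. Correction, 359 (2018), 821--822.

\bibitem{FSS} J.~Fr\"ohlich, B.~Simon, T.~Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50 (1976), 79--95.

\bibitem{GT} B.~Gess, P.~Tsatsoulis. Synchronization by noise for the stochastic quantization equation in dimensions 2 and 3. \emph{Stoch. Dyn.} 20 (2020).

\bibitem{GJ74} J.~Glimm, A.~Jaffe. $\varphi^4_2$ quantum field model in the single-phase region: differentiability of the mass and bounds on critical exponents. \emph{Phys. Rev. D} 10 (1974), 536--539.

\bibitem{GJS} J.~Glimm, A.~Jaffe, T.~Spencer. Phase transitions for $\varphi^4_2$ quantum fields. \emph{Comm. Math. Phys.} 45 (1975), 203--216.

\bibitem{GHS} R.~B. Griffiths, C.~A. Hurst, S.~Sherman. Concavity of magnetization of an Ising ferromagnet in a positive external field. \emph{J. Math. Phys.} 11 (1970), 790--795.

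\bibitem{GH19} M.~Gubinelli, M.~Hofmanov\'a. Global solutions to elliptic and parabolic $\Phi^4$ models in Euclidean space. \emph{Comm. Math. Phys.} 368 (2019), 1201--1266.

\bibitem{GH} M.~Gubinelli, M.~Hofmanov\'a. A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory. \emph{Comm. Math. Phys.} 384 (2021), 1--75.

\bibitem{GRS} F.~Guerra, L.~Rosen, B.~Simon. Boundary conditions for the $P(\phi)_2$ Euclidean field theory. \emph{Ann. Inst. H. Poincar\'e Sect. A} 25 (1976), 231--334.

\bibitem{GPPS} T.~S. Gunaratnam, C.~Panagiotis, R.~Panis, F.~Severo. Random tangled currents for $\varphi^4$: translation invariant Gibbs measures and continuity of the phase transition. arXiv:2211.00319 (2022).

\bibitem{HM} M.~Hairer, K.~Matetski. Discretisations of rough stochastic PDEs. \emph{Ann. Probab.} 46 (2018), 1651--1709.

\bibitem{LSU} O.~A. Lady\v{z}enskaja, V.~A. Solonnikov, N.~N. Ural'ceva. \emph{Linear and quasi-linear equations of parabolic type}. American Mathematical Society, 1968.

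\bibitem{Lieb} E.~H. Lieb. A refinement of Simon's correlation inequality. \emph{Comm. Math. Phys.} 77 (1980), 127--135.

\bibitem{MR} O.~A. McBryan, J.~Rosen. Existence of the critical point in $\phi^4$ field theory. \emph{Comm. Math. Phys.} 51 (1976), 97--105.

\bibitem{MoW} A.~Moinat, H.~Weber. Space-time localisation for the dynamic $\Phi^4_3$ model. \emph{Comm. Pure Appl. Math.} 73 (2020), 2519--2555.

\bibitem{MW} J.-C. Mourrat, H.~Weber. Global well-posedness of the dynamic $\Phi^4$ model in the plane. \emph{Ann. Probab.} 45 (2017), 2398--2476. Numbering as in the arXiv version of January 2015.

\bibitem{Park} Y.~M. Park. Convergence of lattice approximations and infinite volume limit in the $(\lambda\phi^4-\sigma\phi^2-\mu\phi)_3$ field theory. \emph{J. Math. Phys.} 18 (1977), 354--366.

\bibitem{PW} J.~Peroni, H.~Weber. Ergodicity of the infinite-volume $\Phi^4_3$ dynamics up to the critical temperature. arXiv:2612.37339 (2026).

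\bibitem{Simon} B.~Simon. Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} 77 (1980), 111--126.

\bibitem{SG} B.~Simon, R.~B. Griffiths. The $(\phi^4)_2$ field theory as a classical Ising model. \emph{Comm. Math. Phys.} 33 (1973), 145--164.

\bibitem{TW} P.~Tsatsoulis, H.~Weber. Spectral gap for the stochastic quantization equation on the 2-dimensional torus. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018), 1204--1249.

\end{thebibliography}

\end{document}
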